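\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tw}{\tilde w}
\newcommand{\bw}{\bar w}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{\bf Separation Rates for the Steady Boundary Layer\\ on a Moving Wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We describe the breakdown of solutions of the steady Prandtl equations on a wall that moves downstream, under an arbitrary smooth adverse pressure gradient. The fluid comes to rest at a station $x^*$ on finitely many interior streamlines. Near each of them the layer either thickens like $|\log(x^*-x)|$, or thickens like $(x^*-x)^{1/k-1/2}$ with an even $k\ge4$, or keeps a bounded thickness and converges after rescaling to a singular steady state. The logarithmic law, predicted formally in the early 1980s, holds for an open dense set of the inflow profiles that lead to breakdown, but not for all of them.
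\end{abstract}

\section{Introduction}

We study the steady Prandtl system
\begin{equation}\label{pr}
\left\{\begin{array}{ll}
uu_x+vu_y=u_{yy}-p'(x),\qquad u_x+v_y=0, & 0<x<X,\ y>0,\\[1mm]
u(x,0)=V(x),\quad v(x,0)=0,\quad u(x,\infty)=U(x), & u(0,y)=u_0(y)>0,
\end{array}\right.
\end{equation}
where $p'$, $U$ and $V$ are smooth and positive on $[0,X]$ and $UU'=-p'$. Thus the pressure gradient is adverse and the wall moves downstream. While $u>0$ the system is parabolic, with $x$ in the role of time. Our purpose is to describe the solution at the first station $x^*$ where positivity is lost.

On a fixed wall, $V=0$, separation is signalled by the vanishing of the wall shear. Goldstein \cite{G} predicted that $u_y(x,0)\sim C\sqrt{x^*-x}$, and Dalibard and Masmoudi \cite{DM} proved this for a class of well-prepared data. Shen, Wang and Zhang \cite{SWZ} obtained the bound $u_y(x,0)\le C(x^*-x)^{1/4}$ for general monotone data. Behaviour beyond the square root law is the subject of the recent paper \cite{DGIM}. The local structure of solutions near separation is one of the open problems in the book \cite[p.~501]{OS}.

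On a moving wall the shear can change sign without any harm to the solution. Moore, Rott and Sears \cite{Mo,Ro,Se} proposed in the 1950s that separation then takes place inside the fluid, where $u$ and $u_y$ vanish together, and the solution was expected to be singular there, see \cite{ST}. By matched asymptotic expansions, Sychev \cite{Sy} and Elliott, Smith and Cowley \cite{ESC} predicted that in general the displacement of the layer grows logarithmically. We know of no proof of these predictions, even for special data. Rigorous work on moving walls, such as \cite{GN}, concerns attached flow. Interior stagnation is listed in \cite[Section~1.1]{DM} as the second way in which a solution can end, and is excluded there by a monotonicity assumption.

We ask which kinds of interior stagnation are possible and which of them is typical. The admissible inflow profiles and their topology are specified in Section~2. They need not be monotone, symmetric or close to any given profile.

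\begin{theo}\label{main}
Suppose that the solution of \eqref{pr} with an admissible inflow profile breaks down at $x^*<X$. Then the set of streamlines on which $u\to0$ as $x\to x^*$ is finite and nonempty. Let $Y(x)$ be the width of a thin stream tube around one of them, and let $u_{\min}(x)$ be the least speed in that tube. Exactly one of the following holds as $x\to x^*$.

(i) $u_{\min}\sim\sqrt{2p'(x^*)(x^*-x)}$, and there are $A>0$ and an even integer $k\ge2$ such that
\[
Y=A\log\frac1{x^*-x}+O(1)\quad\text{if }k=2,\qquad Y\sim A\,(x^*-x)^{\frac1k-\frac12}\quad\text{if }k\ge4.
\]

(ii) $u_{\min}=o(\sqrt{x^*-x})$, the width $Y$ is bounded, and in the tube $u_{yy}$ lies between two positive constants.

Among the profiles with $x^*<X$, those with a single stagnating streamline, of type (i) with $k=2$, form an open dense set. For every choice of $p$, $U$ and $V$ there are also profiles whose stagnating streamlines are all of type (ii).
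\end{theo}

The predicted logarithmic singularity is therefore generic, but it is not universal.

Our gradient estimate parallels an idea of Fila, V\'azquez and Winkler \cite{FVW} for the rescaled fast diffusion equation. That equation has regular steady states $(D+|x|^2)^{-\mu/2}$, which become singular at $D=0$. They replace the constant $D$ by an unknown function and bound it by powers. The exponent is a root of an indicial equation, so that the linear terms cancel and the sign of the quadratic terms decides. For constant $p'$, the Prandtl system has the steady states $u=D+p'y^2/2$, which stagnate at $D=0$. We treat $D=u-u_y^2/(2p')$ in the same way and obtain
\[
u_y^2\le2p'u+Cu^{3/2}.
\]
This estimate makes the rescaled solutions compact, and its sharp constant is used to identify their limit in case (ii). Unlike those of \cite{FVW}, our steady states intersect each other as functions of the stream function, so comparison alone does not finish the proof. The missing information comes from an integrated zero number (Lemma~\ref{sign}).

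Section~2 restates the results in von Mises variables, in a sharper form. Sections~3--5 prove the classification, and Section~6 deals with generic and exceptional data. Some remaining questions are collected in Section~7.

\medskip
\noindent{\sc Notations.} We write $g=p'$ and $g_0=\min g>0$. The letters $c$ and $C$ denote positive constants that may change from line to line. For $P=(x_1,\psi_1)$ we put $Q_r(P)=[x_1-r^{4/3},x_1]\times[\psi_1-r,\psi_1+r]$.

\section{The flow in von Mises variables}

Let $\psi=\int_0^yu\,dy$ and $w(x,\psi)=u^2$. For positive solutions, \eqref{pr} is equivalent to
\begin{equation}\label{vm}
w_x=\sqrt w\,w_{\psi\psi}-2g(x)
\end{equation}
for $\psi>0$, with $w(x,0)=V^2$, $w(x,\infty)=U^2$ and $w(0,\cdot)=w_0$, see \cite[Chapter~2]{OS}. The streamlines are the lines $\psi=\mathrm{const}$, and
\begin{equation}\label{dict}
y=\int_0^\psi\frac{d\psi}{\sqrt w},\qquad u_y=\tfrac12w_\psi,\qquad \kappa:=u_{yy}=\tfrac12\sqrt w\,w_{\psi\psi}=\tfrac12w_x+g .
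\end{equation}

The set $\cD$ of admissible data consists of the positive $w_0\in C_b^3([0,\infty))$ with $w_0(\infty)=U(0)^2$ that satisfy the corner conditions $w_0=V^2$ and $\sqrt{w_0}\,w_0''-2g=(V^2)'$ at $x=\psi=0$. It carries the $C_b^3$ topology. By standard quasilinear theory \cite{LSU} there is a unique bounded classical solution, which can be continued, and depends differentiably on the data, as long as $\inf w$ stays away from zero. Let $x^*\le X$ be the end of its interval of existence, and let $\cD^*=\{w_0\in\cD:x^*<X\}$.

The function $B=w+2p$ satisfies
\begin{equation}\label{head}
\cH B=0,\qquad \cH:=\partial_x-\sqrt w\,\partial_\psi^2 .
\end{equation}
Hence $w$ is bounded up to $x^*$. Since $\cH(w-U^2)=0$, we also have $|w-U^2|\le\eps+C_\eps e^{Cx-\psi}$ for every $\eps>0$. Near the wall, $K(r-\psi)_+^{4/3}$ is a lower barrier if $\frac49K^{3/2}>2\max g$ and $r$ is small. Thus $w$ is bounded away from zero near the wall and near infinity, and we are in the following local situation:
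\begin{equation}\label{H}
\begin{array}{l}
w\text{ is a smooth, positive, bounded solution of \eqref{vm} in }[x_0,x^*)\times I,\\
\text{where $I$ is a compact interval, and }w\ge c\text{ near the ends of }I.
\end{array}
\end{equation}

\subsection{Main results for the von Mises equation}

\begin{theo}\label{class}
Assume \eqref{H}. Then $w$ extends continuously to $x=x^*$, and the set $\Sigma=\{\psi:w(x^*,\psi)=0\}$ is finite. Let $\psi_*\in\Sigma$, and put $t=x-x^*$, $\xi=\psi-\psi_*$, $g_*=g(x^*)$. Exactly one of the following holds near $(x^*,\psi_*)$.

(i) (Inviscid point of order $k$.) There are $a>0$ and an even $k\ge2$ such that
\begin{equation}\label{inv}
w=\big(2g_*|t|+a\xi^k\big)\big(1+O(|t|^{1/2}+|\xi|^{2/3})\big).
\end{equation}

(ii) (Viscous point.) We have $c\le\kappa\le C$ and $\min_\psi w=o(|t|)$. Moreover, locally uniformly for $t\le0$ and $\xi\in\R$,
\begin{equation}\label{visc}
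r^{-4/3}\,w(x^*+r^{4/3}t,\psi_*+r\xi)\to(9g_*/2)^{2/3}|\xi|^{4/3}\qquad\text{as }r\to0.
\end{equation}
\end{theo}

\begin{theo}\label{gen}
(i) The data in $\cD^*$ for which $\Sigma$ is a single inviscid point of order $2$ form a set that is open in $\cD$ and dense in $\cD^*$.

(ii) There are data in $\cD^*$ for which every point of $\Sigma$ is viscous.
\end{theo}

Some remarks on these statements follow.

\noindent{\bf 1.} Theorem~\ref{class} is local. It also applies to wakes, and to non-monotone flows on a fixed wall, whenever \eqref{H} holds.

\noindent{\bf 2.} In case (i) the leading term $2g_*|t|$ is Bernoulli's law, and viscosity only selects the shape $a\xi^k$. In case (ii) viscosity balances the pressure: the limit in \eqref{visc} is the flow $u=g_*y^2/2$.

\noindent{\bf 3.} Theorem~\ref{main} follows from these two theorems. If $x^*<X$, the continuation criterion gives $\Sigma\ne\emptyset$. By \eqref{dict}, $Y=\int_{|\xi|<r}w^{-1/2}d\xi$. Inserting \eqref{inv} we obtain the stated laws, with $A=a^{-1/2}$ for $k=2$ and
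\[
A=a^{-1/k}(2g_*)^{\frac1k-\frac12}\int_\R(1+\eta^k)^{-1/2}d\eta\qquad\text{for }k\ge4.
\]
At a viscous point $w^{-1/2}=w_{\psi\psi}/(2\kappa)\le Cw_{\psi\psi}$. Since $w_\psi$ is bounded by \eqref{est} below, so is $Y$.

\section{Auxiliary results for the transformed problem}

We assume \eqref{H} until the end of Section~5. By interior estimates we may shrink $I$ so that all derivatives of $w$ are bounded near the parabolic boundary of $[x_0,x^*)\times I$. The linearization of \eqref{vm} is $\cL=\cH-\kappa/w$. Differentiating \eqref{vm} gives
\begin{equation}\label{id}
\cL w_\psi=0,\qquad \cL w_x=-2g',\qquad \cL(\psi w_\psi)=-2w_x-4g,\qquad \cH\kappa=\frac{\kappa(\kappa-g)}{w},
\end{equation}
and concavity gives
\begin{equation}\label{pow}
\cH w^\beta\ge-2\beta g\,w^{\beta-1},\qquad0<\beta<1.
\end{equation}

We use Sturm's theorem in the following form \cite{An}. Let $z$ solve a linear homogeneous uniformly parabolic equation with smooth coefficients on a rectangle, and let $z\ne0$ on the lateral sides. Then the number of sign changes of $z$ is nonincreasing in time. After the initial time the number of zeros is finite and nonincreasing, and it drops whenever there is a multiple zero.

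The first estimate below is the counterpart of the barrier in \cite[Lemma~4.1]{FVW}, and is a gradient bound of the type found by Modica \cite{Md}. The second is in the spirit of Aronson and B\'enilan \cite{AB}.

\begin{lem}\label{basic}
We have
\begin{equation}\label{est}
w_\psi^2\le8g\sqrt w+Cw^{3/4},\qquad w_{\psi\psi}\ge-C,\qquad |w_x|+|\kappa|\le C.
\end{equation}
If $\mu=w(P)$ is small, then
\begin{equation}\label{loc}
|\kappa(P)|\le C\mu^{-1/4}\sup_{Q_{\mu^{3/4}}(P)}|w_\psi| .
\end{equation}
For the problem of Section~2 the constants are locally uniform in $w_0\in\cD$.
\end{lem}

\begin{proof}
Near a point where $w_\psi\ne0$ we can regard $S=u_y^2$ as a function of $(x,u)$. It satisfies Crocco's equation
\[
\mathcal A S:=uS_x-SS_{uu}+\tfrac12S_u^2-gS_u=0 .
\]
For $\bar S=2gu+Ku^\alpha$ we compute
\[
\mathcal A\bar S=2g'u^2+Kg\,\alpha(3-2\alpha)u^{\alpha-1}+K^2\alpha\big(1-\tfrac\alpha2\big)u^{2\alpha-2}.
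\]
Take the root $\alpha=3/2$. For large $K$ we have $\mathcal A\bar S=2g'u^2+\frac38K^2u>0$, and $S<\bar S$ on the parabolic boundary. At a first point of contact $S=\bar S>0$, so Crocco's variables are available there. At that point $S_u=\bar S_u$, $S_{uu}\le\bar S_{uu}$ and $S_x\ge\bar S_x$, which gives $\mathcal A\bar S\le0$. This contradiction proves the first estimate. In particular, $w^{3/4}$ is Lipschitz in $\psi$.

At a first zero of $\kappa+K\sqrt w$, formulas \eqref{id} and \eqref{pow} give $\cH(\kappa+K\sqrt w)\ge K^2>0$, which is impossible. So for large $K$ we get $w_{\psi\psi}\ge-2K$, and also $w_x\ge-2g-C\sqrt w$.

Now let $\mu=w(P)$ be small, $P=(x_1,\psi_1)$. The bounds already proved give $w\le C\mu$ and $|w_\psi|\le C\mu^{1/4}$ in $Q_{\mu^{3/4}}(P)$. Fix $\eps$ so small that at each station of this cylinder the oscillation of $\sqrt w$ over $J=\{|\psi-\psi_1|\le\eps\mu^{3/4}\}$ is at most $\sqrt\mu/8$. Since $2(\sqrt w)_x\le w_{\psi\psi}$, the mean of $\sqrt w$ over $J$ has $x$-derivative at most $C\mu^{-1/2}$. Hence $w\ge\mu/4$ in $Q_{c\mu^{3/4}}(P)$.

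After we rescale $w$, $x$ and $\psi$ by $\mu$, $\mu$ and $\mu^{3/4}$, the equation is uniformly parabolic in this cylinder. Interior estimates for \eqref{vm} give $|\kappa(P)|\le C$, and those for $\cL w_\psi=0$ give \eqref{loc}. Where $w$ is not small the same argument applies in a cylinder of fixed size. All constants depend only on $g$, on $\sup w$, and on the bounds for $w$ and $1/w$ near the parabolic boundary, and these are locally uniform in $w_0$.
\end{proof}

By \eqref{est}, $w$ extends continuously to $x=x^*$. It is smooth up to $x^*$ away from $\Sigma$. The next lemma says that a broad region of slow fluid cannot persist.

\begin{lem}\label{plat}
Let $x_1<x_2\le x^*$, and let $w\le M$ on $[x_1,x_2]\times J$, where $J$ is an interval of length $2L$. Then
\begin{equation}\label{pl}
2\int_{x_1}^{x_2}g\,dx\le\max_Jw(x_1,\cdot)+2M^{3/2}L^{-2}(x_2-x_1).
\end{equation}
In particular, if $w(x_1,\cdot)\le\mu\le g_0(x^*-x_1)$ on an interval $J$, then $|J|\le C\mu^{3/4}$.
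\end{lem}

\begin{proof}
Let $m(x_2)$ be the right side of \eqref{pl} minus the left side, and let $\psi_1$ be the centre of $J$. As long as $m\ge0$, the maximum principle for $\cH$ gives $w\le m(x)+ML^{-2}(\psi-\psi_1)^2$. Since $w>0$, the function $m$ cannot vanish before $x^*$. For the last statement take $x_2=x_1+\mu/g_0$ and, by \eqref{est}, $M=C\mu$.
\end{proof}

Let $h_k(s,\psi)=e^{s\partial_\psi^2}\psi^k$ be the heat polynomials, and let $\rho=(|s|+\psi^2)^{1/2}$. Expansions of the following kind are classical, cf.\ \cite{AV}.

\begin{lem}\label{taylor}
Let $F$ be bounded in $\{s<0,\ \rho<r\}$ and satisfy $|F_s-F_{\psi\psi}|\le C\rho^\beta|s|^{-2/3}$, where $\beta\ge0$ and $\gamma=\beta+2/3$ is not an integer. Then $F=\sum_{i<\gamma}a_ih_i+O(\rho^\gamma)$. The constants depend only on $\beta$, $r$, $C$ and $\sup|F|$.
\end{lem}

\begin{proof}
Let $F_j$ be the heat potential of the restriction of $F_s-F_{\psi\psi}$ to $\{2^{-j-1}r<\rho\le2^{-j}r\}$. Then $|F_j|\le C2^{-j\gamma}$, and $F_j$ is caloric for $\rho<2^{-j-1}r$. Let $T_j$ be its Taylor polynomial at the origin of parabolic degree $n=\lfloor\gamma\rfloor$. The coefficients of degree $i$ are $O(2^{-j(\gamma-i)})$, and
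\[
|F_j-T_j|\le C2^{-j\gamma}\min\{(2^j\rho)^n,(2^j\rho)^{n+1}\}.
\]
Summing over $j\ge0$ gives the expansion for $\sum F_j$. The remainder $F-\sum F_j$ is bounded and caloric, so it has such an expansion too.
\end{proof}

\section{Inviscid stagnation}

Fix $\psi_*\in\Sigma$ and translate $\psi$ so that $\psi_*=0$. Put $P_*=(x^*,0)$ and $t=x-x^*$. We first show, by an improvement of flatness, that if $B$ is nearly constant at one small scale then $w_{\psi\psi}$ is bounded.

\begin{lem}\label{flat}
There are $\eta,r_0>0$ with the following property. If
\begin{equation}\label{fl}
\osc_{Q_{2r_1}(P_*)}B\le\eta\,r_1^{4/3}\qquad\text{for some }r_1\le r_0,
\end{equation}
then $|w_{\psi\psi}|\le C$ and $w\ge g_0|t|$ in a neighbourhood of $P_*$. The constant and the neighbourhood depend only on $r_1$ and on the constants of Lemma~\ref{basic}.
\end{lem}

\begin{proof}
Let $P=(x_1,\psi_1)$ be close to $P_*$, with $x_1<x^*$ and $\mu=w(P)$. Put
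\[
E(r)=\osc_{Q_r(P)}B+\mu+r^2,\qquad \Pi(x)=2\int_x^{x_1}g,\qquad s=-\int_x^{x_1}\sqrt\Pi,\qquad F=w-\Pi .
\]
Then $\Pi$ is comparable to $|s|^{2/3}$, and $|F|\le E=E(r)$ in $Q_r(P)$. Since $w_{\psi\psi}\ge-C$, in $Q_{r/2}(P)$ we have
\begin{equation}\label{bv}
|w_\psi|+\int_{|\psi-\psi_1|\le r/2}|w_{\psi\psi}|\,d\psi\le CE/r .
\end{equation}
Moreover,
\begin{equation}\label{heat}
F_s-F_{\psi\psi}=\Pi^{-1/2}\big(\sqrt w-\sqrt\Pi\big)w_{\psi\psi},
\end{equation}
and $|\sqrt w-\sqrt\Pi|\le E^{1/2}$. By \eqref{bv}, the heat potential of the right side over $Q_{r/2}(P)$ is at most
\[
CE^{3/2}r^{-1}\sup_s\int_{-Cr^2}^s(s-s')^{-1/2}|s'|^{-1/3}ds'\le CE^{3/2}r^{-2/3}.
\]
Suppose that $E\le r^{4/3}$. The rest of $F$ is caloric and bounded by $CE$. So for $\theta\le1/4$, in $Q_{\theta r}(P)$ the function $F$ differs from an affine function of $\psi$ by at most
\[
R=C\big(\theta^2+(Er^{-4/3})^{1/2}\big)E .
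\]
Since $F(x_1,\cdot)\ge0$ and $F(P)=\mu$, the slope of this affine function is at most $(\mu+2R)/(\theta r)$ in absolute value. Hence $E(\theta r)\le3\mu+6R+\theta^2r^2$. We can therefore fix $\theta$ and then $\eta$ so that
\[
E(r)\le3\eta r^{4/3}\quad\Longrightarrow\quad E(\theta r)\le3\mu+\tfrac12\theta^{5/3}E(r).
\]

Take $r_0\le\eta^{3/2}$ and put $\Lambda=3\eta r_1^{-1/3}$. By \eqref{fl}, $E(r_1)\le\Lambda r_1^{5/3}$ if $P$ is close enough to $P_*$. By induction $E(r)\le\Lambda r^{5/3}$ for $r=\theta^jr_1$, as long as $6\mu\le\Lambda r^{5/3}$. The last such $r$ is comparable to $\mu^{3/5}$, so \eqref{bv} and \eqref{loc} give $|\kappa(P)|\le C\mu^{3/20}$. Near $P_*$ it follows that $w_x\le-g_0$, $w\ge g_0|t|$ and $|\kappa|/w\le C|t|^{-17/20}$.

Finally, with $u=\sqrt w$, the function $\omega=w_{\psi\psi}$ satisfies
\[
\omega_x=u\omega_{\psi\psi}+2u_\psi\omega_\psi+\big(\kappa/w-u_\psi^2/u\big)\omega .
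\]
Let $\chi(\psi)$ be a cut-off function. At a positive spatial maximum of $\chi^2\omega$ we have $\chi^2\omega_{\psi\psi}\le C\omega$ and
\[
2\chi^2u_\psi\omega_\psi=-4\chi\chi'u_\psi\omega\le\chi^2u_\psi^2\omega/u+4\chi'^2u\omega .
\]
As $u\omega=2\kappa$ is bounded, $(\chi^2\omega)_x\le C+C|t|^{-17/20}\chi^2\omega$ at that point. Gronwall's lemma bounds $\omega$ from above, and \eqref{est} bounds it from below.
\end{proof}

The appearance of heat polynomials in the next result parallels the theory of Herrero and Vel\'azquez \cite{HV1} for semilinear blow-up. The last step uses the spectral gap of the Hermite operator, as in \cite{Es}.

\begin{prop}\label{pinv}
If \eqref{fl} holds, then either \eqref{inv} holds or $\psi_*$ is an interior point of $\Sigma$.
\end{prop}

\begin{proof}
From now on $\Pi$, $s$ and $F$ are defined with $x_1=x^*$. By \eqref{heat} and Lemma~\ref{flat},
\begin{equation}\label{pot}
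|F_s-F_{\psi\psi}|\le C|s|^{-2/3}|F| .
\end{equation}
We have $0\le F(0,\psi)\le C\psi^2$ and $|F_x|\le C\sqrt w\le C\rho^{2/3}$, so $F=O(\rho^2)$.

If $F=O(\rho^k)$ for an integer $k\ge2$, then Lemma~\ref{taylor} gives
\begin{equation}\label{exp}
F=a\,h_k+O(\rho^{k+2/3}).
\end{equation}
If $a=0$, a second application with $\beta=k+2/3$ gives $F=O(\rho^{k+1})$. So either \eqref{exp} holds for some $k\ge2$ with $a\ne0$, or $F=O(\rho^N)$ for every $N$.

In the first case $k$ is even and $a>0$, because $F(0,\cdot)\ge0$. Then \eqref{inv} follows from $h_k=\psi^k+O(|s|)$, $|s|\le C\Pi\rho^{2/3}$ and $\rho^k\le C(\Pi+\psi^k)$.

In the second case let $\chi$ be a cut-off function equal to $1$ near $0$. Write $\chi F=f(\sigma,z)$, with $\sigma=-\log|s|$ and $z=\psi/\sqrt{|s|}$. The operator $\mathcal O=-\partial_z^2+\frac z2\partial_z$ is self-adjoint in $L^2(e^{-z^2/4}dz)$, with eigenvalues $j/2$, $j\ge0$. By \eqref{pot}, for $\sigma\ge\sigma_0$ we have in this norm
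\[
\|f_\sigma+\mathcal Of\|\le\tfrac1{16}\|f\|+C\exp(-ce^\sigma).
\]
Let $N\in\mathbb N+\frac14$. The number $M_N=\sup_{\sigma\ge\sigma_0}e^{N\sigma}\|f\|$ is finite. Apply Duhamel's formula forward from $\sigma_0$ to the modes above $N$, and backward from $\infty$ to those below $N$. This gives
\[
M_N\le e^{N\sigma_0}\|f(\sigma_0)\|+8\sup_{\sigma\ge\sigma_0} e^{N\sigma}\|f_\sigma+\mathcal Of\|\le\tfrac12M_N+(CN)^N .
\]
Taking $N$ close to a small multiple of $e^\sigma$, we find $\|f(\sigma)\|\le C\exp(-c'e^\sigma)$. Hence $\int_{|\psi|<r}F^2d\psi\to0$ as $s\to0$ for small $r$, and $w(x^*,\cdot)$ vanishes near $0$.
\end{proof}

\section{Viscous stagnation and proof of Theorem~\ref{class}}

In this section we suppose that \eqref{fl} fails at $\psi_*=0$. After a scaling of $x$ and $\psi$ we may assume that $g_*=1$, and we use $t$ in place of $x$. By \eqref{est} the functions $r^{-4/3}w(r^{4/3}t,r\psi)$ are precompact as $r\to0$. We call their limits \emph{blow-ups}.

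A blow-up $\bw\ge0$ is defined for $t\le0$ and $\psi\in\R$. It is convex in $\psi$ and Lipschitz in $t$, and it satisfies \eqref{pl} and
\begin{equation}\label{bu}
\bw(0,0)=0,\qquad\bw_t\ge-2,\qquad\bw_\psi^2\le8\sqrt{\bw}.
\end{equation}
Where $\bw>0$ the convergence is smooth and $\bw$ solves \eqref{vm} with $g=1$. We write $\bar\kappa$ and $\bar\cH$ for the corresponding quantities. A blow-up of $\bw$ at the origin is again a blow-up of $w$. Since \eqref{fl} fails, no blow-up equals $2|t|$.

\begin{lem}\label{conv}
In a neighbourhood of $P_*$ we have $w(0,\psi)\ge c|\psi|^{4/3}$ and $\kappa\ge c$. Every interval in this neighbourhood on which $w(t,\cdot)\le\mu$ has length at most $C\mu^{3/4}$.
\end{lem}

\begin{proof}
If the first bound fails, some blow-up vanishes at $(0,1)$, say, and by convexity on $\{0\}\times[0,1]$. Blowing up again, we may assume that $\bw(0,\psi)=0$ for all $\psi\ge0$. Then $\bw\le2|t|$ for $\psi\ge0$, so the convex function $\bw(t,\cdot)$ is nonincreasing. Applying \eqref{pl} on $[t,0]\times[\psi,\psi+2L]$ and letting $L\to\infty$, we get $\bw\ge2|t|$. The strong maximum principle now gives $\bw\equiv2|t|$, a contradiction.

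The statement on intervals follows from Lemma~\ref{plat} if $\mu\le g_0|t|$. Otherwise it follows from $w\ge c|\psi|^{4/3}-C|t|$.

Suppose that $P_j\to P_*$ and $\limsup\kappa(P_j)\le0$. Rescale about $P_j$ with $r=w(P_j)^{3/4}$. A limit $\hat w$ has $\hat w(0,0)=1$, $\hat\kappa\ge0$ and $\hat\kappa(0,0)=0$. By \eqref{id} and the strong maximum principle, $\hat w(0,\cdot)$ is affine on its interval of positivity around $0$. Since $\hat w^{3/4}$ is Lipschitz, it follows that $\hat w(0,\cdot)\equiv1$. This contradicts the statement on intervals.
\end{proof}

We can now fix a rectangle $[t_0,0)\times[-r,r]$ in which $\kappa\ge c$, and such that $w\ge c$ and $\psi w_\psi\ge c$ for $|\psi|\ge r/2$. At each station $w_\psi$ has exactly one zero $\psi_0(t)$, and it is simple. The next lemma is the central step.

\begin{lem}\label{sign}
Let $\bw$ be a blow-up and let $t<0$. Then $\bw_t(t,\cdot)$ does not take both signs on $\{\bw(t,\cdot)>0\}$.
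\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(-r,r)$ equal $1$ on $[-r/2,r/2]$. With $\beta=1/g$ put
\[
Z=\chi\,\big(\beta w_t+\tfrac12\beta'\psi w_\psi\big).
\]
By \eqref{id}, $\cL(\beta w_t+\frac12\beta'\psi w_\psi)=\frac12\beta''\psi w_\psi$. On the support of $\chi'$ the solution is smooth up to $t=0$ and $|w_\psi|\ge c$. Hence
\begin{equation}\label{force}
\cL Z=b\,w_\psi,
\end{equation}
where $b$ is smooth, vanishes near $\psi=\pm r$, and $b_\psi$ is bounded up to $t=0$.

Let $n(\cdot)$ be the number of sign changes on $[-r,r]$. For a smooth function $z$ with $z(\pm r)=0$ define
\[
\cI_t[z]=\int_\R\Big(n\big(z-\lambda w_\psi(t,\cdot)\big)-1\Big)\,d\lambda .
\]
The integrand is nonnegative for $\lambda\ne0$. Let $T(t,t')$ be the solution operator of $\cL z=0$ with zero boundary values. Since $\cL w_\psi=0$, Sturm's theorem gives
\begin{equation}\label{I1}
\cI_t[T(t,t')z]\le\cI_{t'}[z],\qquad t'\le t<0.
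\end{equation}

Next put $R=z/w_\psi$. We claim that
\[
\cI_t[z]=\lim_{\eps\to0}\Big(\int_{|\psi-\psi_0|>\eps}|R_\psi|\,d\psi-|R(\psi_0+\eps)-R(\psi_0-\eps)|\Big)<\infty .
\]
Indeed, for almost every $\lambda$ the zeros of $z-\lambda w_\psi$ are simple. If $z(\psi_0)=0$, then $R$ is smooth, and the zeros are $\psi_0$ and the solutions of $R=\lambda$. If $z(\psi_0)\ne0$, the zeros are the solutions of $R=\lambda$, and $R$ has a simple pole at $\psi_0$. For small $\eps$ it then takes on $\{0<|\psi-\psi_0|<\eps\}$ exactly the values outside the interval between $R(\psi_0\pm\eps)$, each of them once. In both cases the claim follows from the area formula. As a consequence,
\begin{equation}\label{I2}
\cI_t[z+hb\,w_\psi]\le\cI_t[z]+h\int_{-r}^r|b_\psi|\,d\psi,\qquad h>0.
\end{equation}

Fix $t<0$, and let $t_j=t_0+jh$ be a partition of $[t_0,t]$. By \eqref{force} and Duhamel's formula, $Z(t)$ is the uniform limit as $h\to0$ of
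\[
Z^h=T(t,t_0)Z(t_0)+h\sum_{j\ge1}T(t,t_j)\big[(bw_\psi)(t_j)\big].
\]
Using \eqref{I1} and \eqref{I2} in turn, we get $\cI_t[Z^h]\le K$, with $K>0$ independent of $h$ and $t$. The number of sign changes is lower semicontinuous, so Fatou's lemma gives $\cI_t[Z(t)]\le K$.

Suppose that at some station $Z>K|w_\psi|$ at one point and $Z<-K|w_\psi|$ at another. Then $Z-\lambda w_\psi$ has at least three sign changes, either for all $\lambda\in(0,K)$ or for all $\lambda\in(-K,0)$, according to the order of the two points. This gives $\cI_t[Z(t)]\ge2K$, which is false.

Along a blow-up sequence, at points where $\bw>0$, we have $Z\to\bw_t$, while the unscaled derivative $w_\psi$ tends to $0$ by \eqref{est}. The lemma follows.
\end{proof}

\begin{prop}\label{pvisc}
If \eqref{fl} fails, then alternative (ii) of Theorem~\ref{class} holds.
\end{prop}

\begin{proof}
Let $\bw$ be a blow-up. By Lemma~\ref{conv}, $\bar\kappa\ge c$ where $\bw>0$, and $\bw\ge c|\psi|^{4/3}-C|t|$. The function $q=\bar\kappa-1=\bw_t/2$ is bounded and satisfies $\bar\cH q=\bar\kappa q/\bw$ where $\bw>0$.

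We first show that $m(t)=\min\bw(t,\cdot)$ vanishes identically. Otherwise there are $t_1<t_2\le0$ with $m>0$ on $[t_1,t_2)$ and $m(t_2)=0$. If $q\ge0$ at some time in $[t_1,t_2)$, the maximum principle keeps it so, and $m$ cannot reach zero. By Lemma~\ref{sign}, therefore, $q\le0$ and $q\not\equiv0$ at each such time.

Take $t_1<t_1'<t_2$ and $M$ large. By the strong maximum principle there is $\eps\in(0,1)$ with $\bar\kappa<1-\eps$ on the parabolic boundary of $[t_1',t_2)\times[-M,M]$. By \eqref{id} the same holds inside, so $\bar\cH\bar\kappa\le-\eps\bar\kappa/\bw$. Comparison with $\bw^{\eps/2}$ by means of \eqref{pow} gives $\bar\kappa\le C\bw^{\eps/2}$. This contradicts $\bar\kappa\ge c$ as $t\to t_2$. Hence $m\equiv0$, and since $\bw$ was arbitrary, $\min_\psi w=o(|t|)$.

By convexity and Lemma~\ref{conv}, $\bw(t,\cdot)$ has exactly one zero. On either side of it, regard $S=\bw_\psi^2/4$ as a function of $u=\sqrt{\bw}$. Then $S_u=2\bar\kappa$, and $0\le S\le2u$ by \eqref{bu}. If $q\ge0$ at some time, this forces $S=2u$ and $q\equiv0$ at that time. So by Lemma~\ref{sign}, $q\le0$ everywhere and $\bw$ is nonincreasing in $t$. Its zero therefore stays at $\psi=0$, and
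\begin{equation}\label{two}
c|\psi|^{4/3}\le\bw\le C|\psi|^{4/3}.
\end{equation}

Suppose that $q<0$ at some point, say with $\psi>0$. Then $-q>0$ on $[t_1,0]\times(0,\infty)$ for some $t_1<0$, and $\bar\cH(-q)\ge0$ there. By \eqref{two},
\[
\bar\cH(\psi^{5/4}+t)\le1-c\psi^{-1/12}<0
\]
on a small interval $(0,\psi_1]$. For $t_2\in[t_1/2,0]$ we compare $-q$ with $\eps(\psi^{5/4}+t-t_2)$ on $[t_1,t_2)\times(0,\psi_1]$. The latter function is negative near $\psi=0$, and one small $\eps$ serves for all $t_2$. We obtain $-q(t_2,\psi)\ge\eps\psi^{5/4}$. Integration in $t_2$ gives $\bw(t_1,\psi)\ge c\psi^{5/4}$, contrary to \eqref{two}.

Thus $q\equiv0$ and $S=2u$, that is, $\bw=(9/2)^{2/3}|\psi|^{4/3}$. This proves \eqref{visc}.
\end{proof}

By Propositions~\ref{pinv} and \ref{pvisc}, each point of $\Sigma$ is inviscid, viscous, or interior to $\Sigma$. Points of the first two kinds are isolated in $\Sigma$. An end point of a maximal nontrivial interval in $\Sigma$ would be of none of the three kinds, so there are no interior points. Hence the compact set $\Sigma$ is finite, and Theorem~\ref{class} is proved.

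\section{Perturbation of the data and proof of Theorem~\ref{gen}}

We return to the problem on the half-line. Let $w_0\in\cD^*$. A tilde marks the objects that belong to a second datum $\tw_0\in\cD$. Where both solutions exist, $z=\tw-w$ satisfies
\begin{equation}\label{diff}
z_x=\sqrt{\tw}\,z_{\psi\psi}+\frac{w_{\psi\psi}}{\sqrt w+\sqrt{\tw}}\,z,\qquad z(x,0)=0 .
\end{equation}

\begin{lem}\label{stab}
Let $\tw_0\to w_0$ in $\cD$.

(i) We have $\liminf\tilde x^*\ge x^*$. If $\Sigma$ contains an inviscid point, then $\tilde x^*\to x^*$.

(ii) If all points of $\Sigma$ are inviscid, then eventually so are all points of $\tilde\Sigma$, and they approach $\Sigma$. Near a point of $\Sigma$ of order $2$ there is at most one point of $\tilde\Sigma$, and it has order $2$.
\end{lem}

\begin{proof}
(i) The first claim is continuous dependence before $x^*$. At an inviscid point, \eqref{inv} gives $w(x^*-\tau,\cdot)<C\tau$ on an interval of length $\tau^{1/2}$. For fixed small $\tau$ the same eventually holds for $\tw$. Since $\tau^{1/2}\gg\tau^{3/4}$, Lemma~\ref{plat} gives $\tilde x^*\le x^*+C\tau$.

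(ii) By (i) and the uniform bound on $\tw_x$, we have $\tw(\tilde x^*+t,\psi)\to w(x^*+t,\psi)$ uniformly for small $|t|$ and $\psi\in I$. The convergence is smooth away from $\Sigma$. At a point of $\Sigma$, \eqref{exp} gives $\osc_{Q_{2r}}B=O(r^2)$. So \eqref{fl} holds for $\tw$ at every $\tilde\psi\in\tilde\Sigma$ with one fixed $r_1$, and these points are inviscid.

The constants in Lemmas~\ref{flat} and \ref{taylor} are then uniform. Thus
\[
\tw(\tilde x^*,\psi)=\tilde a\,(\psi-\tilde\psi)^2+O(|\psi-\tilde\psi|^{8/3})
\]
uniformly, with $\tilde a\ge0$. Near a point of order $2$ this forces $\tilde a\to a>0$, which gives the last claim.
\end{proof}

The next lemma removes viscous points by means of a monotone family of data, a device familiar from \cite{FRS,MM}.

\begin{lem}\label{novisc}
The data for which all points of $\Sigma$ are inviscid are dense in $\cD^*$.
\end{lem}

\begin{proof}
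Let $0\le\zeta\in C_c^\infty(0,\infty)$, $\zeta\not\equiv0$. For small $\sigma>0$ let $w^\sigma$ have the datum $w_0-\sigma\zeta$. By comparison $x^*(\sigma)$ is nonincreasing, so it is differentiable almost everywhere. We show that $w=w^\sigma$ has no viscous point if $\sigma$ is a point of differentiability.

Suppose that it has one. Take a rectangle $[x_1,x^*)\times J$ around it in which $w_{\psi\psi}>0$, with $w\ge c$ near the lateral sides. Let $\tw=w^{\sigma+\delta}$ with $\delta>0$ small, so that $\tilde x^*>x^*-C\delta$. At $x=x_1$ the quotient $(w-\tw)/\delta$ converges to a positive solution of the linearized problem. So $w-\tw\ge c\delta$ there, on a neighbourhood of $J$.

Near an end point $\psi_1$ of $J$ the coefficients of \eqref{diff} are bounded, and $e^{-Kx}(\eps^2-(\psi-\psi_1)^2)_+^2$ is a subsolution for large $K$. Hence $w-\tw\ge c\delta$ on the lateral sides for $x<\tilde x^*$. Since $w_{\psi\psi}>0$, positive constants are subsolutions of \eqref{diff} in the rectangle. We conclude that $\min_Jw(x^*-C\delta,\cdot)\ge c\delta$ for all small $\delta$. This contradicts $\min_Jw=o(x^*-x)$.
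\end{proof}

To remove the orders $k\ge4$ we steer the solution with the help of backward uniqueness, in the spirit of \cite{HV2}.

\begin{lem}\label{steer}
Let $0<x_1<x^*$, $\phi\in C_c^\infty(0,\infty)$ and $\eps\in(0,1)$. There is $\zeta\in C_c^\infty(0,\infty)$ such that, for $\tw_0=w_0+\delta\zeta$ and small $\delta>0$, the quotient $Z=(\tw-w)/\delta$ satisfies
\[
\|Z(x_1)-\phi\|_{L^\infty(0,\infty)}+\|Z(x_1)-\phi\|_{C^3(I)}\le\eps .
\]
If all points of $\Sigma$ are inviscid and $x_1\ge x^*/2$, then moreover $\tilde x^*\ge x^*-C\delta$ and
\begin{equation}\label{Zb}
|Z-\phi|\le C\big(\eps+(x^*-x_1)^{1/2}\big)\qquad\text{for }x_1\le x<\min(x^*,\tilde x^*),
\end{equation}
where $C$ depends only on $w$ and $\phi$.
\end{lem}

\begin{proof}
Let $T$ now be the solution operator of $\cL z=0$ on the half-line with $z(x,0)=0$. Then $Z(x_1)\to T(x_1,0)\zeta$ as $\delta\to0$. The theorem of Lions and Malgrange \cite{LM} gives backward uniqueness in $L^2$ for uniformly parabolic Dirichlet problems with Lipschitz leading coefficient and bounded lower order coefficients. Applied to the adjoint problem, it shows that $T(x_1-\tau,0)C_c^\infty$ is dense in $L^2$. The operator $T(x_1,x_1-\tau)$ is bounded from $L^2$ to $L^\infty\cap C^3(I)$, and $T(x_1,x_1-\tau)\phi\to\phi$ in that space as $\tau\to0$. This proves the first claim.

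If all points are inviscid, then Lemma~\ref{flat} and the regularity of $w$ away from $\Sigma$ give $|w_{\psi\psi}|\le C$ and $w\ge c(x^*-x)$ on the whole half-line. The coefficient of $z$ in \eqref{diff} is then $O((x^*-x)^{-1/2})$. The maximum principle for $Z-\phi$ gives \eqref{Zb}. Hence $\tw\ge c(x^*-x)-C\delta$, which gives the bound for $\tilde x^*$.
\end{proof}

\begin{lem}\label{drop}
Suppose that all points of $\Sigma$ are inviscid and that one of them has order $k\ge4$. For each $x_1$ close enough to $x^*$ there are data $\tw_0$ arbitrarily close to $w_0$ such that $\tw_\psi$ has a multiple zero near that point, at a station in $(x_1,\tilde x^*)$.
\end{lem}

\begin{proof}
Translate the point to $\psi=0$ and use the notation $\Pi,s,\rho,F$ of Proposition~\ref{pinv}. Let $s_1$ correspond to $x_1$. Apply Lemma~\ref{steer} with $\phi'=1$ near $0$ and $\eps=1/8$, and put $d=\delta^{1/(k-1)}$. We consider stations with $s_1\le s\le-\delta$. There $x^*-x\ge c\delta^{2/3}\gg\delta$, so $\tw$ exists and $|Z|\le C$.

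In the region $|\psi|\le3|s|^{1/6}$, both $w$ and $\tw$ are comparable to $\Pi$, because $|F|\le C\rho^4$. Schauder estimates on cylinders of radius $|s|^{1/2}$ give, for $|\psi|\le2|s|^{1/6}$,
\[
|s|^{1/2}|Z_\psi|+|s||Z_{\psi\psi}|\le C,\qquad|w_{\psi\psi}|\le C\rho^4/|s| ,
\]
with $C$ independent of $s_1$ and $\delta$. By \eqref{diff},
\[
Z_s-Z_{\psi\psi}=\big(\sqrt{\tw/\Pi}-1\big)Z_{\psi\psi}+\frac{w_{\psi\psi}Z}{\sqrt\Pi\,(\sqrt w+\sqrt{\tw})}.
\]
Let $\hat Z=\chi(\psi|s|^{-1/6})Z$, where $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. The cut-off produces errors $O(1/|s|)$, supported where $\rho^4\ge|s|^{2/3}$. Therefore
\[
|\hat Z_s-\hat Z_{\psi\psi}|\le C(\rho^4+\delta)|s|^{-5/3}\qquad\text{on }\R .
\]

We differentiate Duhamel's formula in $\psi$. If $|s_1|$ is small and $|\psi|\le|s_1|^{1/2}$, the contribution of $\hat Z(s_1)$ is within $1/4$ of $1$. Hence
\begin{align*}
|\hat Z_\psi-1|&\le\tfrac14+C\int_{s_1}^s(s-s')^{-1/2}(\psi^4+|s'|^2+\delta)|s'|^{-5/3}ds'\\
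&\le\tfrac14+C|s_1|^{5/6}+C(\psi^4+\delta)|s|^{-7/6}.
\end{align*}
Note that $\delta\le d^3$. So for small $|s_1|$, on each compact subset of $\{s<0\}$ we have $|Z_\psi(d^2s,d\psi)-1|\le1/2$ once $\delta$ is small. By \eqref{exp} and interior estimates,
\[
G(s,\psi):=\delta^{-1}\tw_\psi(d^2s,d\psi)=ka\,h_{k-1}(s,\psi)+Z_\psi(d^2s,d\psi)+o(1)
\]
on such sets as $\delta\to0$.

For $s<0$ the function $h_{k-1}(s,\cdot)$ is an odd Hermite polynomial of degree at least $3$, so it takes negative values on $(0,\infty)$. Choose $s_2<0$ such that $ka\,h_{k-1}(s_2,\psi_2)<-2$ for some $\psi_2>0$. Choose $M>\psi_2$ such that $h_{k-1}(s,M)>0$ for $s\in[s_2,0]$. Finally choose $s_3\in(s_2,0)$ such that $ka\,h_{k-1}(s_3,\cdot)>-1/4$ on $[0,M]$.

For small $\delta$, the function $G$ is positive on the lateral sides and on the top of $[s_2,s_3]\times[0,M]$, and negative at $(s_2,\psi_2)$. At the last time at which $\min_{[0,M]}G\le0$, it has a multiple zero.
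\end{proof}

\begin{prop}\label{pgen}
Statement (i) of Theorem~\ref{gen} holds.
\end{prop}

\begin{proof}
Openness follows from Lemma~\ref{stab}. Let $\mathcal U$ be an open set that meets $\cD^*$. By Lemma~\ref{novisc} it contains a datum with only inviscid points. For this datum choose an interval $(\psi_-,\psi_+)\supset\Sigma$ with $w_\psi(x^*,\psi_\pm)\ne0$. By Lemma~\ref{stab} we may shrink $\mathcal U$ so that $\mathcal U\subset\cD^*$ and, for each of its solutions, all points of $\Sigma$ are inviscid and lie in $(\psi_-,\psi_+)$. We may also assume that $w_\psi(x,\psi_\pm)\ne0$ for all these solutions, from one common station up to breakdown.

By Sturm's theorem the number of zeros of $w_\psi(x,\cdot)$ in $[\psi_-,\psi_+]$ is eventually equal to a constant $N(w_0)$, and the zeros are then simple. Choose $w_0\in\mathcal U$ with the least value of $N$. If it had a point of order $k\ge4$, we could apply Lemma~\ref{drop} with $x_1$ so late that $w_\psi(x_1,\cdot)$ has exactly $N(w_0)$ zeros, all simple. Then $\tw_\psi(x_1,\cdot)$ has the same number of zeros, and this number drops later. So $N(\tw_0)<N(w_0)$, a contradiction. Thus all points of $\Sigma$ have order $2$.

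Now apply Lemma~\ref{steer} with $\phi=-1$ near one point of $\Sigma$ and $\phi=1$ near the others. Choose $\eps$ and $x_1$ so that the right side of \eqref{Zb} is at most $1/2$. Near the first point $\tw\le w-\delta/2$, so $\tilde x^*<x^*$. Near the others $\tw\ge\delta/2$. By Lemma~\ref{stab}, for small $\delta$ the set $\tilde\Sigma$ is a single point of order $2$.
\end{proof}

Viscous points are obtained as a threshold between early and late breakdown, like the threshold solutions of \cite{MM}.

\begin{prop}\label{pex}
Statement (ii) of Theorem~\ref{gen} holds.
\end{prop}

\begin{proof}
Consider the moving bumps
\[
\underline w=A(x)\,\varphi_+^{4/3},\qquad\varphi=1-(\psi-\psi_0-\nu x)^2,\qquad|\nu|\le1,\qquad A'=-40A^{3/2}.
\]
Where $\varphi>0$ we have $\sqrt{\underline w}\,\underline w_{\psi\psi}=\frac19A^{3/2}(16-40\varphi)$. Treating the cases $\varphi\le1/5$ and $\varphi\ge1/5$ separately, we find
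\[
\underline w_x-\sqrt{\underline w}\,\underline w_{\psi\psi}\le-\tfrac89A^{3/2}+\tfrac83A<-2\max g,
\]
provided that $A\ge A_0$ with $A_0$ large. Let $A(0)=2A_0$, and fix $\ell\le1$ with $A\ge A_0$ on $[0,\ell]$.

Take any $w_0\in\cD$. The scaling $w\mapsto r^{-4/3}w(r^{4/3}x,r\psi)$ does not change the bounds for $g$. So we may assume that $X>\ell$ and that $w_0$ and $V^2$ exceed $2A_0$. Comparison with the bumps shows that $x^*>\ell$ for this datum.

Let $J=[1-\ell/8,1+\ell/8]$, and let $\tw_0\in\cD$ agree with $w_0$ outside $J$. Each point $(x,\psi)$ with $\ell/2\le x\le\ell$ lies in a bump with $\nu=\pm1$, at distance $\ell/4$ from its leading edge, and this bump can be chosen so that its initial support misses $J$. Hence $\tw\ge c$ at such points, and
\begin{equation}\label{gap}
\tilde x^*\notin(\ell/2,\ell].
\end{equation}

Choose such a datum $w_1\le w_0$ with $w_1<\mu$ for $|\psi-1|\le L=\ell/16$. Its solution is bounded by a constant $M$ independent of $\mu$. Put
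\[
\bw=\mu-g_0x+K(x)(\psi-1)^2,\qquad K(0)=2M/L^2,\qquad K'=2K^3/g_0 .
\]
For small $\mu$ and $0\le x\le\mu/g_0$, Young's inequality gives
\[
\bw_x-\sqrt{\bw}\,\bw_{\psi\psi}+2g\ge g_0/2-2K\sqrt\mu>0 .
\]
By comparison on $|\psi-1|\le L$, the solution with datum $w_1$ breaks down no later than $\mu/g_0<\ell/2$.

Now consider the data $(1-\sigma)w_0+\sigma w_1$ for $0\le\sigma\le1$. By lower semicontinuity there is a least $\sigma_0>0$ with $x^*(\sigma_0)\le\ell/2$. By \eqref{gap}, $x^*(\sigma)>\ell$ for $\sigma<\sigma_0$. So $x^*$ is discontinuous at $\sigma_0$, and by Lemma~\ref{stab}~(i) the corresponding solution has no inviscid point.
\end{proof}

Propositions~\ref{pgen} and \ref{pex} complete the proof of Theorem~\ref{gen}, and with it that of Theorem~\ref{main}.

\section{Comments and open problems}

\noindent{\bf 1.} In \cite{FVW} the linear mode that fixes the rate is inherited from the tail of the data, and the rates fill an interval. Here the mode is selected at a finite point and must be a heat polynomial, so the inviscid rates are discrete. We have shown that the orders $k\ge4$ are exceptional. We expect that each of them occurs, but we have not constructed them.

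\medskip
\noindent{\bf 2.} At a viscous point we have not determined the exact order of $u_{\min}$. The power series solutions that begin with $u=(x^*-x)^j+p'y^2/2$ suggest integer powers of $x^*-x$. It is also open whether $u$ is smooth in $(x,y)$ at every viscous point.

\medskip
\noindent{\bf 3.} The case $p'(x^*)=0$ is not covered, and neither is a wall that moves upstream. In the latter case the flow is reversed near the wall and the von Mises transformation is not available.

\medskip
\noindent{\bf 4.} Our results concern the Prandtl system with a prescribed pressure. The interaction with the outer flow, which is expected to resolve the singularity in the Navier--Stokes equations, is discussed formally in \cite{ESC}.

\bigskip
\noindent{\bf Key words:} Prandtl equations, boundary layer separation, moving wall, Moore--Rott--Sears criterion, singular steady state, generic singularity.

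\medskip
\noindent{\bf MSC 2020:} 35Q35, 76D10, 35K65, 35B40.

\end{document}
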